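\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}\newcommand{\A}{\mathbf A}\newcommand{\T}{\mathbf T}
\newcommand{\Oo}{\mathcal O}\newcommand{\mM}{\mathcal M}\newcommand{\mN}{\mathcal N}
\newcommand{\mK}{\mathcal K}\newcommand{\mE}{\mathcal E}\newcommand{\mA}{\mathcal A}
\newcommand{\fm}{\mathfrak m}\newcommand{\Lint}{L^{\mathrm{int}}}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Frob}{Frob}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fitt}{Fitt}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\ad}{ad}
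\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GSp}{GSp}

\begin{document}

\title[The Bloch--Kato conjecture for the symmetric square]{Congruences on symplectic and orthogonal groups and the Bloch--Kato conjecture for the symmetric square}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a newform of weight $k$ and level $N$, and let $\ell>2k+1$ be a good prime at which the Galois representation of $f$ has large image. We do not assume that $f$ is ordinary at $\ell$. Under a local condition at the primes dividing $N$, we prove that at every critical point $2r\geq k+2$ the Selmer group of the symmetric square of $f$ is finite and satisfies the upper bound predicted by the Bloch--Kato conjecture. For $N=1$, under a condition on $\ell$ that holds for all regular primes, we prove the exact Bloch--Kato formula at all of these points but seven. No Euler system is used. The upper bound comes from congruences with a tamely ramified family of Klingen Eisenstein series, and the lower bound from congruences with a CAP form on a definite orthogonal group.
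\end{abstract}

\maketitle

\section{Introduction}

The conjecture of Bloch and Kato \cite{BK} expresses the valuation of a critical $L$-value as the length of a Selmer group. Let $f$ be a newform of weight $k$ and level $N$, with $\lambda$-adic representation $\rho$, where $\lambda\mid\ell$. The critical points of $L(\Sym^2f,s)$ to the right of the centre are the even integers $2r$ with $k\le 2r\le 2k-2$. Put $T=\Sym^2\rho(1-2r)$, let $\Sel$ be the Bloch--Kato Selmer group of $T\otimes\Q_\ell/\Z_\ell$, and let $\Lint$ be the quotient of $L(\Sym^2f,2r)$ by its integral period (see section \ref{s2}). Throughout the paper $k+2\le 2r\le 2k-2$, and we assume:
\begin{itemize}
\item[(H1)] $\ell>2k+1$ and $\ell\nmid N$;
\item[(H2)] the image of $\bar\rho$ contains $\SL_2(\F_\ell)$;
\item[(H3)] $H^2(\Q_v,T/\lambda T)=0$ for every prime $v\mid N$.
\end{itemize}
The $\lambda$-part of the conjecture then says that $\length\Sel=\ord_\lambda\Lint$. We prove two theorems.

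\begin{thm}\label{A}
The group $\Sel$ is finite, and $\length\Sel\le\ord_\lambda\Lint$.
\end{thm}

\begin{thm}\label{B}
Let $N=1$ and $k+8\le 2r\le 2k-10$. With $\omega$ the cyclotomic character mod $\ell$, assume that
\begin{itemize}
\item[(H4)] the $\omega^{-j}$-eigenspace of $\mathrm{Cl}(\Q(\mu_\ell))\otimes\F_\ell$ is zero for $1\le j\le 4r-2k$.
\end{itemize}
Then $\length\Sel=\ord_\lambda\Lint$.
\end{thm}

Neither theorem assumes that $f$ is ordinary, and neither assumes that an auxiliary $L$-value or Fourier coefficient is a unit. Condition (H4) holds for all regular primes.

Our starting point is the paper of Klosin \cite{Kl}. For forms of level $4$ and $2r=k+1$, he bounds a Selmer group from below by means of congruences between CAP and non-CAP forms on $\mathrm U(2,2)$, following Ribet \cite{Ri}. His bound is the conjectured one only if two twisted $L$-values are simultaneously units, and such congruences are not usually expected to give upper bounds. We deal with these two difficulties as follows.

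For Theorem \ref{A} we apply Ribet's method over the group ring $\Lambda$ of an abelian $\ell$-extension of $\Q$, ramified at primes $q_1,\dots,q_s$ chosen as in Kolyvagin's method. The result is an equation $\delta\theta'=\theta y$. Here $\delta$ lies in the Fitting ideal of a Selmer module, $\theta$ interpolates twists of $\Lint$, and $\theta'$ interpolates twists of $L(f,r)$. Modulo a large power of $\ell$ the element $\theta$ has $s$ trivial zeros, while $\theta'$ has none. We arrange that $\delta$ vanishes to order exactly $s$, with leading coefficient $1$. The leading terms then show that $y$ divides $\theta'$ at the trivial character, so that $\delta$ divides $\theta$ there. This reverses the usual inequality.

For Theorem \ref{B} we lift $f$ to a definite orthogonal group, where the inner product is an integral perfect pairing. The main point is to show that the lift is non-zero mod $\lambda$. We reduce this to a statement about products of sections of line bundles on a modular curve in characteristic $\ell$.

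The results have several limitations. We do not treat the point $2r=k+1$ of \cite{Kl}. Equality is proved only in level one, and not at the seven points $k+2$, $k+4$, $k+6$, $2k-8,\dots,2k-2$. Theorem \ref{B}, unlike Theorem \ref{A}, uses Galois representations for Siegel modular forms of degree greater than two, whose construction rests on Arthur's classification \cite{Ar}.

For trivial character the point $2r=k$ was settled by Diamond, Flach and Guo \cite{DFG}. Loeffler and Zerbes \cite{LZ} use an Euler system to bound Selmer groups for ordinary forms twisted by suitable non-quadratic characters; their hypotheses exclude the untwisted symmetric square of a form with trivial character. Congruences with Klingen Eisenstein series go back to Kurokawa and Mizumoto \cite{Mi}, and were applied to Selmer groups by Urban \cite{Ur} and Dummigan \cite{Du}; see also \cite{BBK}. Congruences on definite orthogonal groups are studied in \cite{CL}. Our use of leading terms in a tame family draws on Mazur--Rubin \cite{MR}, Kurihara \cite{Ku} and Wake \cite{Wa}. For Ribet's method applied to leading terms and over group rings, compare \cite{DDP} and \cite{DK}.

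Section \ref{s2} fixes notation. Sections \ref{s3} and \ref{s4} contain the automorphic input for Theorem \ref{A}, and sections \ref{s5} and \ref{s6} that for Theorem \ref{B}. Both proofs are completed in section \ref{s7}.

\section{Notation and Terminology}\label{s2}

\subsection{Modular forms}
Fix an isomorphism $\C\cong\overline\Q_\ell$. A number is \emph{integral} if it lies in $\overline\Z_\ell$, and \emph{unit} means a unit of this ring. Let $E/\Q_\ell$ be finite and large enough, with ring of integers $\Oo$, uniformizer $\lambda$ and residue field $\F$. Frobenius elements are arithmetic, and the cyclotomic character $\epsilon$ has Hodge--Tate weight $1$. We write $e(z)=e^{2\pi iz}$.

Let $f=\sum a_ne(nz)$ have character $\chi$, and put $f^c=\sum\bar a_ne(nz)$. For $v\nmid N\ell$ the eigenvalues $\alpha_v,\beta_v$ of $\rho(\Frob_v)$ are the roots of $X^2-a_vX+\chi(v)v^{k-1}$. Set
\[
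m=2r-k+1,\qquad \nu=2k-2-2r,\qquad U=\rho(1-r).
\]
Thus $3\le m\le k-1$, $\nu$ is even, $k=m+1+\nu$ and $T=(\Sym^2U)(-1)$.

A subscript $R$ on an $L$-function means that the Euler factors at the primes dividing $R$ are removed. Petersson products are not divided by the volume. Choose $\Omega_f$ so that $\xi_0(g)=\langle g,f^c\rangle/\Omega_f$ maps $S_k(\Gamma_0(N),\bar\chi;\Oo)$ onto $\Oo$. This is Hida's canonical period, the quotient of $\langle f,f\rangle$ by the congruence number. Put
\[
\Lint=\frac{L_N(\Sym^2f,2r)}{\pi^{2m+k-1}\,\Omega_f}.
\]
It is non-zero, since the Euler product converges. By (H1)--(H3) the omitted Euler factors, the Tamagawa numbers and the global torsion terms are units. This gives the form of the conjecture stated above; compare \cite{DFG}, \cite{Du}.

\subsection{Tame families}
Let $h\ge1$. Let $Q$ be a finite set of primes $q\nmid N$ such that $q\equiv1\pmod{\ell^h}$ and $\ell$ is an $\ell^h$-th power mod $q$. Let $\Delta_q$ be the quotient of $(\Z/q)^\times$ of order $\ell^h$, and put
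\[
\Delta=\prod_{q\in Q}\Delta_q,\qquad\Lambda=\Oo[\Delta],\qquad\overline\Lambda=\overline\Z_\ell[\Delta],\qquad R=N\prod_{q\in Q}q .
\]
The tautological character $\Psi:G_\Q\to\Lambda^\times$ is trivial on $G_{\Q_\ell}$. We regard characters $\psi$ of $\Delta$ as Dirichlet characters mod $R$, and denote the trivial one by $\mathbf 1$. A collection of numbers or modular forms $g_\psi$ is an \emph{integral family} if $g_\psi=\sum_{\sigma\in\Delta}\psi(\sigma)g_\sigma$ with all $g_\sigma$ integral.

\subsection{Selmer groups}
The weights of $T$ are $1-2r$, $k-2r$ and $2k-1-2r$. Exactly one is positive and none is zero. By Fontaine--Laffaille theory $H^0(\Q_\ell,\overline T)=0$, where $\overline T=T/\lambda T$. So the cohomology of $T$ over $\Q_\ell$ is computed by free $\Oo$-modules in degrees $1$ and $2$, and $H^1_f(\Q_\ell,T)$ is a direct summand of rank one in the first of them.

For a finite $\Lambda$-module $A$, let $G_\Q$ act on $A$ through $\Psi^2$. For a multiple $R'$ of $R$, let $\Sel_{R'}(A)$ consist of the classes in $H^1(\Q,T\otimes_\Oo A)$ that are unramified outside $R'\ell$ and lie in $H^1_f(\Q_\ell,T)\otimes A$ at $\ell$. By the preceding paragraph this functor is left exact. Hence
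\[
\Sel_{R'}(A)=\Hom_\Lambda(X_{R'},A)
\]
for a finitely generated $\Lambda$-module $X_{R'}$. If $Q=\emptyset$, then $X_N$ is dual to $\Sel$ by (H3).

\begin{lemma}\label{FL}
Let $U_1,U_2$ be lattices in crystalline representations of $G_{\Q_\ell}$ with weights in an interval of length $\ell-2$, and let $A$ be a finite $\Oo/\lambda^n$-module. Suppose an extension of $U_2/\lambda^n$ by $U_1\otimes A$, killed by $\lambda^n$, is a subquotient of a crystalline lattice with weights in the same interval. Then its class lies in the image of $H^1_f(\Q_\ell,\Hom(U_2,U_1))\otimes A$.
\end{lemma}

\begin{proof}
The extension comes from an extension of Fontaine--Laffaille modules. These are classified by the cokernel of $1-\varphi$, which is right exact in $A$; see \cite[\S4]{BK}, \cite[\S2.1]{DFG}.
\end{proof}

\section{The symmetric square $L$-function in a tame family}\label{s3}

\begin{prop}\label{theta}
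There is $\theta_Q\in\overline\Lambda$ such that, for all $\psi$,
\[
\psi(\theta_Q)=\frac{L_R(\Sym^2(f\otimes\psi),2r)}{\pi^{2m+k-1}\,\Omega_f}.
\]
\end{prop}

\begin{proof}
For $R=1$ this follows from Zagier's formula \cite{Za}, which writes $\Lint$ as a unit times the value of $\xi_0$ on an integral modular form. (That form need not be cuspidal, but $\xi_0$ is integral on it because $\bar\rho$ is irreducible.) For $R>1$ we prove a twisted version of that formula.

Let $P_j$ be the $j$-th Poincar\'e series in $S_k(\Gamma_0(R^2),\bar\chi)$. Put $\eta=\chi\psi^2$ and $\mathcal P_\psi=\sum_{j\ge1}\psi^2(j)j^\nu P_{j^2}$. Then
\begin{equation}\label{poinc}
\langle\mathcal P_\psi,f^c\rangle=\frac{(k-2)!}{(4\pi)^{k-1}}\,\frac{L_R(\Sym^2(f\otimes\psi),2r)}{L_R(\eta^2,2m)}.
\end{equation}
By Petersson's formula for the cusps $\infty$ and $0$, the $n$-th coefficient of the Fricke transform of $\mathcal P_\psi$ is
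\[
\pm2\pi i^kn^{(k-1)/2}\sum_{(c,R)=1}\frac{\chi(c)}{cR}\sum_{j\ge1}\psi^2(j)\,\mathrm{Kl}(j^2\bar R,n\bar R;c)\,j^{-m}J_{k-1}\Bigl(\frac{4\pi j\sqrt n}{cR}\Bigr).
\]
Here $\mathrm{Kl}$ is the Kloosterman sum and $R\bar R\equiv1\pmod c$. The sums converge absolutely because $m\ge3$, and the summand is even in $j$.

Apply Poisson summation to $j$ modulo $cR$, with dual variable $t$. In terms of the Gegenbauer polynomial $C^{(m)}_\nu$,
\[
\int_{\mathbf R}x^{-m}J_{m+\nu}(x)e^{-iux}dx=\frac{2^m\nu!\,(m-1)!}{i^\nu(2r-1)!}(1-u^2)^{m-1/2}C_\nu^{(m)}(u)
\]
for $|u|<1$, and the integral is zero otherwise. The finite Fourier transform is
\[
\psi^2(c)\,g_\psi(t)\,c\sum_{c'\mid c}\mu(c/c')\varrho(c').
\]
Here $g_\psi(t)=\sum_{j\bmod R}\psi^2(j)e(jt/R)$, and $\varrho(c')$ is the number of roots of $x^2+tx+n$ mod $c'$. Write $t^2-4n=DF^2$ with $D<0$ fundamental. The sum over $c$ is evaluated in \cite[Proposition 3]{Za}. We find that the $n$-th coefficient of the Fricke transform of $\pi^{-2m}L_R(\eta^2,2m)\mathcal P_\psi$ is a fixed unit times
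\[
\sum_{t^2<4n}g_\psi(t)\,n^{\nu/2}C^{(m)}_\nu\Bigl(\frac t{2\sqrt n}\Bigr)\,H_\psi(D)\sum_{c_1c_2\mid F}\mu(c_1)\,\eta\chi_D(c_1)\,\eta^2(c_2)\frac{F^{2m-1}}{c_1^mc_2^{2m-1}},
\]
where $H_\psi(D)=|D|^{m-1/2}\pi^{-m}L_R(\eta\chi_D,m)$. Every factor other than $H_\psi(D)$ is visibly an integral family.

Put $R_1=|D|R$, and let $\hat\phi$ be the finite Fourier transform of $\eta\chi_D$ mod $R_1$. Since $\eta\chi_D(-1)=(-1)^m$,
\[
L_R(\eta\chi_D,m)=\pm\frac{(2\pi i)^m}{2\,m!\,R_1}\sum_{0\le j<R_1}\hat\phi(j)B_m(j/R_1).
\]
So $H_\psi(D)$ is an integral family if $\ell\nmid D$. If $\ell\mid D$, then $\hat\phi(j)$ is $\sqrt{\ell}\,(\frac j\ell)$ times an integral family depending only on $j$ mod $R_1/\ell$. Only the leading term of $B_m$ can give a denominator in $H_\psi(D)$, and that denominator is $\ell$. It cancels, because $\sum_{j\bmod\ell}(\frac j\ell)j^m\equiv0$ for $0<m<(\ell-1)/2$.

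By the $q$-expansion principle, the Fricke involution and the trace to level $N$ preserve integrality. Apply them, then apply $\xi_0$ and use \eqref{poinc}.
\end{proof}

\begin{lemma}\label{thetap}
There is $C_1\ne0$, independent of $h$ and $Q$, and $\theta'_Q\in\overline\Lambda$ with
\[
\psi(\theta'_Q)=C_1\,L_{2R}(f\otimes\psi,r)\,L_{2R}(f\otimes\psi\chi_{-4},r).
\]
These values are non-zero.
\end{lemma}

\begin{proof}
Expand the two characters mod $4R$ in additive characters; the coefficients are integral families. By Manin's continued fraction argument, the numbers $\int_0^\infty f(j/4R+iy)y^{r-1}dy$ lie in the $\Z[1/2R]$-span of a fixed finite set. So they have bounded denominators. The Euler products converge at $r$.
\end{proof}

\section{Eisenstein series}\label{s4}

We use adelic holomorphic Siegel modular forms of degree two and weight $\det^{m+1}\otimes\Sym^\nu$, with values in homogeneous polynomials of degree $\nu$ in $X,Y$. An eigenform is \emph{associated} to a Galois representation if, for almost all $v$, the eigenvalues of $\Frob_v$ are $v^{1/2}$ times its spin Satake parameters in the unitary normalization.

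\begin{prop}\label{eis}
There are such forms $\mE_\psi$, of a common principal level divisible only by primes dividing $2R$, and a linear form $\mathcal B$ that is integral on integral forms, with the following properties.
\begin{itemize}
\item[(i)] $\mE_\psi$ is an eigenform associated to $U\psi\oplus(U\psi)^\vee(1)$.
\item[(ii)] At each cusp the images of the $\mE_\psi$ under Siegel's operator form an integral family of cusp forms.
\item[(iii)] For a constant $C_2\ne0$ independent of $h$, $Q$ and $\psi$,
\[
\mathcal B(\mE_\psi)=C_2\,\frac{L_{2R}(f\otimes\psi,r)\,L_{2R}(f\otimes\psi\chi_{-4},r)}{L_{2R}(\Sym^2(f\otimes\psi),2r)}.
\]
\end{itemize}
\end{prop}

\begin{proof}
Let $P\subset\GSp_4$ be the Klingen parabolic, consisting of the matrices with last row $(0,0,0,*)$. Its Levi factor modulo the centre is $\GL_2$. Induce $\pi_f\otimes\psi|\det|^s$ from it, and put $s_0=(m-1)/2$. Write $Z=\left[\begin{smallmatrix}\tau&z\\z&\tau'\end{smallmatrix}\right]$, and let $w_0$ be the partial inversion with $\tau'\mapsto-1/\tau'$.

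Choose a section as follows. At infinity take the one that corresponds at $s=s_0$ to $f(\tau)X^\nu$. At $v\nmid2R$ take the spherical one. At $v\mid 2R$ take the one supported on $P(\Q_v)w_0K_v$, whose value on $w_0K_v$ is the new vector of $\pi_{f,v}$ twisted by $\psi\circ\det$. Here $K_v$ is the principal congruence subgroup of level $v$ if $v\in Q$, and a fixed small principal congruence subgroup if $v\mid2N$.

The Eisenstein series is regular at $s_0\ge1$. Indeed the local intertwining integrals converge for $\mathrm{Re}\,s>0$, since $\pi_f$ is tempered, and their Euler product converges for $\mathrm{Re}\,s>1/2$. Let $\mE_\psi$ be its value at $s_0$. It is holomorphic, because the section is. The constant term along $P$ of a holomorphic form has only one exponent, so the constant term of $\mE_\psi$ is the section itself. At a point of $\GSp_4(\widehat\Z)$ this is zero, or a value of $\psi$ times a translate of $f$ under $\GL_2(\widehat\Z)$. This proves (i) and (ii).

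Let $H$ be the product of the Siegel unipotent radical and the torus $\Q(i)^\times$ that preserves the form $X^2+Y^2$ up to scalars. Let $\mathcal B$ be the Bessel period for $H$, with trivial character on the torus, and with the part of the torus inside the level subgroup given volume one. Concretely, one takes the Fourier coefficient at the identity matrix, averages this polynomial over the unit circle, and sums over finitely many prime-to-$\ell$ translates. So $\mathcal B$ is integral.

There are two orbits of $H(\Q)$ on $P(\Q)\backslash\GSp_4(\Q)$, and only the open orbit, that of $w_0$, contributes. Hence $\mathcal B(\mE_\psi)$ is a product of local integrals of Whittaker functions. At $v\nmid2R$ the local integral is
\[
\frac{L_v(s+\frac12,\pi_f\otimes\psi)\,L_v(s+\frac12,\pi_f\otimes\psi\chi_{-4})}{L_v(2s+1,\pi_f\otimes\psi,\Sym^2)}
\]
by \cite[Theorems 1.3--1.6 and \S6]{BFF}. At $v\mid2R$ the support of the section lies in the open orbit, and the integrand is $1$ on it. So the local integral is a volume. It is a fixed non-zero number if $v\mid 2N$. If $v\in Q$ it is a power of $v$, which we absorb in $\mathcal B$.

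At infinity and $s=s_0$ we must average over the circle the absolutely convergent integral
\[
\iint\tau'^{-m-1}\Bigl(X-\frac z{\tau'}Y\Bigr)^\nu e\Bigl(-\frac{z^2}{\tau'}-\tau'\Bigr)dz\,d\tau'
=\frac{(2\pi)^m}{i^{m+1}\Gamma(m)}\int_{-1}^1(X+iuY)^\nu(1-u^2)^{m-1}du .
\]
Here $z\in\mathbf R$ and $\tau'\in i+\mathbf R$. The identity follows by expanding in $Y$ and using the integrals of Gauss and Hankel. The average of $(X+iuY)^\nu$ is $2^{-\nu}\binom{\nu}{\nu/2}(1-u^2)^{\nu/2}$, so the result is non-zero.
\end{proof}

Let $\mathcal H$ be the spherical Hecke algebra over $\Lambda$ away from $2R\ell$. By (i), the eigenvalues of the $\mE_\psi$ come from a homomorphism $\mathcal H\to\Lambda$. Let $\T$ be the quotient of $\mathcal H$ that acts faithfully on the tensor product of $\Lambda$ with the space of cusp forms of our weight and level. Let $J\subset\Lambda$ be the image of the kernel of $\mathcal H\to\T$. Thus there is a surjection $\T\to\Lambda/J$.

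Put $\mathcal P_2=\det(1-2^{-1}\Psi^2(\Frob_2)\Frob_2\mid T)\in\Lambda$ if $N$ is odd, and $\mathcal P_2=1$ otherwise. It is not a zero divisor.

\begin{prop}\label{denom}
For a suitable $C_1$, independent of $h$ and $Q$, we have $J\theta'_Q\subset\mathcal P_2\theta_Q\overline\Lambda$.
\end{prop}

\begin{proof}
Write $\mE_\psi=\sum_\sigma\psi(\sigma)\mE_\sigma$. Take a smooth toroidal compactification of the Siegel threefold over $\overline\Z_\ell$, with boundary $\partial$, and let $\mathcal V$ be the automorphic bundle of our weight. By (ii) and the $q$-expansion principle, the restriction of each $\mE_\sigma$ to $\partial$ is integral.

By Lan and Suh \cite{LS}, in the form given in \cite[Theorem 5.1]{CG}, the higher cuspidal coherent cohomology in weight $(k_1,k_2)$ vanishes mod $\lambda$ when $k_2\ge4$ and $0\le k_1-k_2\le\ell-4$. Our weight is $(k,m+1)$, so $H^1(\mathcal V(-\partial))=0$. Thus there are integral forms $\mathcal G_\sigma$ such that $\mathcal G_\sigma-\mE_\sigma$ is cuspidal.

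Suppose $t\in\mathcal H$ maps to $0$ in $\T$ and to $j\in J$. Then $j\sum\sigma\mE_\sigma=t\sum\sigma\mathcal G_\sigma$ is integral. Apply $\mathcal B$ and use (iii).
\end{proof}

\section{The inner product of a theta lift}\label{s5}

In this section and the next, the hypotheses of Theorem \ref{B} are in force. So $m$ is odd and $9\le m\le k-9$. Put
\[
a=\frac{m+1}2,\qquad b=\Bigl\lfloor\frac m4\Bigr\rfloor,\qquad w=2(a-b).
\]
Then $b\ge2$, $4b\le m-1$ and $2w\le k-4$. By (H4) and \cite{Ri}, the numbers $\zeta(1-j)$ are units for even $j$ with $2\le j\le2m-2$.

By (H2) and the Chebotarev theorem, there are infinitely many primes $p\equiv11\pmod{12}$ that are primitive roots mod $\ell$ and satisfy $a_p\equiv0\pmod\lambda$. Fix one that is large in terms of $k$ and $\ell$. Let $\mathcal D$ be the definite quaternion algebra of discriminant $p$. Let $V=\mathcal D^a$, with quadratic form $\mathrm n$ the sum of the reduced norms. Its dimension is $2m+2$. The maximal lattices in $V$ are unimodular if $a$ is even, and have discriminant $p^2$ if $a$ is odd.

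For a lattice $L$ and a harmonic polynomial $P$, write $\vartheta_{L,P}=\sum_{x\in L}P(x)e(\mathrm n(x)z)$. Let $\mM$ be the module of $\mathrm O(V)$-equivariant functions $\varphi$ that attach to each maximal lattice $L$ a harmonic polynomial $\varphi_L$ of degree $\nu$ on $L\otimes\Oo$. With $(P,P')=P(\partial)P'$, and sums taken over classes of lattices, put
\[
\langle\varphi,\varphi'\rangle=\sum_L\frac{(\varphi_L,\varphi'_L)}{\#\Aut L},\qquad
\Theta\varphi=\sum_L\frac{\vartheta_{L,\varphi_L}}{\#\Aut L}\in S:=S_k(\Gamma_0(p);\Oo).
\]
By (H1) the numbers $\#\Aut L$ are units and the pairing is perfect. For $v\nmid p\ell$, let $t_v$ be $v^{-m}$ times Kneser's neighbour operator. It is self-adjoint, and Eichler's commutation relation \cite{Ra} reads
\begin{equation}\label{eich}
\Theta\circ t_v=\Bigl(v^{1-k}T_{v^2}+\sum_{|j|<m}v^j\Bigr)\circ\Theta .
\end{equation}

Let $\Tr$ be the trace from level $p$ to level $1$, and $w_p$ the Atkin--Lehner involution. Define
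\[
(\mathbf e,\xi)=\begin{cases}\bigl(\Tr/(p+1),\ \xi_0\circ\Tr\bigr)&a\text{ even},\\ \bigl(1-\Tr/(p+1),\ \xi_0\circ\Tr\circ w_p\bigr)&a\text{ odd}.\end{cases}
\]
Then $\mathbf e$ is a projector on $S$. Also $\xi\circ\mathbf e\equiv\xi\pmod\lambda$, because $a_p\equiv0$.

\begin{lemma}\label{over}
Let $L_0\subset V$ be an even lattice with $L_0^\vee/L_0\cong\F_p^{2j}$, where $2\le j\le a$. Then $\sum_{L\supset L_0}\vartheta_{L,P}$, the sum being over maximal lattices, is a unit depending only on $j$ times $\mathbf e\,\vartheta_{L_0,P}$. Moreover $\Theta\mM\subset\mathbf eS$.
\end{lemma}

\begin{proof}
Let $\vartheta'$ be the theta series of the set of vectors of integral norm in $L_0^\vee$. The transformation formula gives $\Tr\vartheta_{L_0,P}=\vartheta_{L_0,P}+(-1)^ap^{1-j}\vartheta'$. For a maximal lattice and odd $a$ the same formula gives trace zero, which proves the last claim.

Now count maximal isotropic subspaces of $L_0^\vee/L_0$. The sum in the lemma is $n_1(p^{j-1}\vartheta_{L_0,P}+\vartheta')$ for even $a$, and $n_1(p^j\vartheta_{L_0,P}+\vartheta')$ for odd $a$. Here $n_1$ is the number of such subspaces through an isotropic line. It is a product of factors $p^i+1$ with $i<a$, hence a unit.
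\end{proof}

Define the \emph{theta lift} $\Phi\in\mM$ by $\langle\Phi,\varphi\rangle=\xi(\Theta\varphi)$. By \eqref{eich} it is an eigenvector of each $t_v$. The eigenvalue is the trace of $\Frob_v$ on
\begin{equation}\label{cap}
\ad^0\rho\ \oplus\bigoplus_{|j|<m}\epsilon^j .
\end{equation}

\begin{prop}\label{rallis}
We have $\Theta\Phi\in\Lint\cdot S$.
\end{prop}

\begin{proof}
Write $\xi=\langle\,\cdot\,,f_1\rangle/\Omega_f$, with $f_1=f$ or $f|w_p$. The Siegel--Weil formula and the doubling method give Rallis's inner product formula \cite{GPSR}, \cite{Ra}. Up to a power of $2$ it reads
\[
\Theta\Phi=\Omega_f^{-1}\cdot\mathrm{mass}\cdot\dim\mathrm{Harm}_\nu\cdot\prod_vZ_v\,f_1 .
\]
Here $Z_v$ is convolution on $\SL_2(\Q_v)$ with the matrix coefficient of the local Schwartz function in the Weil representation.

The dimension is a unit. The mass is a unit times $\zeta(-m)\prod_{j=1}^m\zeta(1-2j)$. For finite $v\ne p$ we have $Z_v=L_v(\Sym^2f,2r)/\zeta_v(m+1)\zeta_v(2m)$. At infinity the function $Pe^{-2\pi\mathrm n}$ generates the discrete series of weight $k$, whose formal degree is $(k-1)/4\pi$. Its squared norm is a unit times $\pi^{-\nu}(P,P)$. So $Z_\infty$ is a unit times $\pi^{1-\nu}$.

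If $a$ is even, $Z_p$ is $p+1$ times the unramified factor. If $a$ is odd, then $Z_p=\sum_u\pm p^{-n_0(u)m-n_1(u)}T_u$ in the Iwahori--Hecke algebra. Here $n_0(u)$ and $n_1(u)$ count the two simple reflections in a reduced word for $u$, and the sign is multiplicative. This is a sum of geometric series whose ratios have eigenvalues $\pm p^{-m}(\alpha_p/\beta_p)^{\pm1}\equiv\mp p^{-m}\not\equiv1$. So in both cases $Z_pf_1$ is integral.

By the functional equation, $\zeta(-m)\zeta(1-2m)/\zeta(m+1)\zeta(2m)$ is a unit times $\pi^{-3m-1}$. The other zeta values and the correcting factors at $p$ are integral. The total power of $\pi$ is $-(2m+k-1)$, as required.
\end{proof}

\section{Congruence}\label{s6}

\subsection{Products of theta series modulo $\lambda$}

\begin{lemma}\label{basis}
Let $j\le k$ be even and positive. Every form in $S_j^{\mathrm{new}}(\Gamma_0(p))$ with coefficients in $\Oo$ is an $\Oo$-linear combination of series $\vartheta_{I,P}$, with $I$ a maximal lattice in $\mathcal D$ and $P$ integral of degree $j-2$.
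\end{lemma}

\begin{proof}
Let $\mathcal X$ be the cuspidal Brandt module of weight $j$ over $\Oo$. It has a perfect pairing; for $j=2$ this uses $\ell\nmid p-1$. By Eichler's theorem the new Hecke algebra $\T^{\mathrm{new}}$ acts faithfully on it. The series $\sum_n\langle T_nx,y\rangle e(nz)$, for $x,y\in\mathcal X$, are combinations of the required kind. They exhaust $\Hom(\T^{\mathrm{new}},\Oo)$ if $\mathcal X$ is cyclic. So it suffices to show that $\mathcal X/\mathfrak n\mathcal X$ has dimension one for each maximal ideal $\mathfrak n$.

The representation $\bar\rho_{\mathfrak n}$ is irreducible. Otherwise it would be $1\oplus\omega^{j-1}$, while the eigenvalues of $\Frob_p$ have ratio $p$. As $p$ is a primitive root, this forces $j=2$, and that case is excluded by \cite{Ma}.

By \cite{FJ}, the quotient of $H^1(Y_0(p),\Sym^{j-2})$ by $\mathfrak n$ therefore has dimension two. The vanishing cycle sequence at $p$ maps it onto $\mathcal X/\mathfrak n\mathcal X$, on which $\Frob_p$ acts as a scalar; this is Mazur's principle, see \cite{JL}. Since $p\not\equiv1$, the two eigenvalues of $\Frob_p$ are distinct. So $\mathcal X/\mathfrak n\mathcal X$ has dimension one.
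\end{proof}

Let $G_w$ be the Eisenstein series of level one and weight $w$ with constant term $1$. It is integral.

\begin{prop}\label{prim}
The functional $\xi$ takes a unit value on some product $g\,h_1\cdots h_{b-1}\,G$. Here $g\in S^{\mathrm{new}}_{\nu+2}(\Gamma_0(p))$ and $h_i\in S_2(\Gamma_0(p))$ have coefficients in $\Oo$, and $G$ is $G_w(z)$ or $G_w(pz)$.
\end{prop}

\begin{proof}
The span of these products is stable under $w_p$, so we may take $\xi=\xi_0\circ\Tr$. Suppose that $\xi$ vanishes mod $\lambda$ on all of them.

We work on $X_0(p)$ over $\overline\F$. It has no elliptic points, and its genus is $\gamma=(p+1)/12$. The modular forms of even weight $j$ are the sections of a line bundle of degree $j\gamma$. Say that a functional on $H^0(\mN)$ is \emph{carried by} an effective divisor $B$ if it kills $H^0(\mN(-B))$. Call it \emph{small} if $\deg B$ can be taken bounded in terms of $k$.

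Let $s_1,s_2$ be sections of $\mN'$ with divisor of common zeros $B$. The base-point-free pencil trick says that $s_1H^0(\mN)+s_2H^0(\mN)=H^0(\mN\otimes\mN'(-B))$ when $\deg\mN>\deg\mN'+2\gamma-2$. For large $p$ this gives:
\begin{itemize}
\item[$(*)$] Let $\xi'$ be a functional on $H^0(\mN\otimes\mN')$, with $\deg\mN\ge\deg\mN'+3\gamma$. If $\xi'(s_1\,\cdot\,)$ and $\xi'(s_2\,\cdot\,)$ are small, then $\xi'$ is carried by $B$ plus a divisor of bounded degree.
\end{itemize}

Let $\mN_0$ be the bundle of cusp forms of weight $\nu+2\ge10$. The reduction $W$ of the integral new forms has codimension $c=2\dim S_{\nu+2}(\SL_2(\Z))$ in $H^0(\mN_0)$. Suppose $\xi'$ kills $W\cdot H^0(\Omega^1)$. The pairing that $\xi'$ defines on $H^0(\mN_0)\times H^0(\Omega^1)$ has rank at most $c$. So $\xi'$ kills $H^0(\mN_0)\cdot W'$ for a subspace $W'\subset H^0(\Omega^1)$ of codimension at most $c$. By Clifford's theorem the base locus of $W'$ has degree at most $2c$. Thus $\xi'$ is small, by $(*)$.

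Now apply $(*)$ a further $b-2$ times, with a base-point-free pencil in $H^0(\Omega^1)$. We find that $\xi(G\,\cdot\,)$ is small on the cusp forms of weight $k-w$, for both choices of $G$. Since $k-w\ge w+4$, we can apply $(*)$ once more. So $\xi$ is carried by $B_0+B_1$, where $B_0$ is the divisor of common zeros of $G_w(z)$ and $G_w(pz)$, and $B_1$ has bounded degree. For large $p$,
\begin{equation}\label{deg}
2\deg(B_0+B_1)<(k-2)\gamma .
\end{equation}

Pass to $X(p)$, whose group $\Gamma=\mathrm{PSL}_2(\F_p)$ has order prime to $\ell$. The composite $\tilde\xi$ of $\xi_0$ with the trace from $X(p)$ is $\Gamma$-invariant. It is carried by the pull-back $\tilde B$ of $B_0+B_1$, and hence by every translate of $\tilde B$. By \eqref{deg}, the bundle of cusp forms of weight $k$ has no $H^1$ after subtracting two divisors of degree at most $\deg\tilde B$. So if two such divisors carry $\tilde\xi$, their greatest common divisor does too. Hence $\tilde\xi$ is carried by a $\Gamma$-invariant divisor $\tilde B'\le\tilde B$.

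A non-cuspidal point of $\tilde B'$ would give an elliptic curve such that all but boundedly many of its $p+1$ quotients by subgroups of order $p$ are zeros of $G_w$. This is impossible for an ordinary curve, since a given curve occurs boundedly often among its quotients. For a supersingular curve the quotients equidistribute over all supersingular curves as $p\to\infty$. Some supersingular curve is not a zero of $G_w$, because $w<\ell-1$. So this case is impossible too.

Thus $\tilde B'$ is supported on the cusps. Its multiplicity there is bounded, since $B_0$ avoids the cusps and $X(p)\to X_0(p)$ is unramified above $0$. Cusp forms of level one vanish to order at least $p$ at every cusp of $X(p)$. So $\tilde\xi$ kills them. On these forms $\tilde\xi=\#\Gamma\cdot\xi_0\ne0$, a contradiction.
\end{proof}

\subsection{The congruence}
For $n\ge1$, let $\mK_n\subset\mM$ consist of the $\varphi$ whose Siegel theta series of degree $n$,
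\begin{equation}\label{siegel}
\sum_L\frac1{\#\Aut L}\sum_{x\in L[1/p]^n}\phi(x)\,\varphi_L\Bigl(\sum_iX_ix_i\Bigr)\,e\bigl(\mathrm{tr}\,\mathrm n(x)Z\bigr),
\end{equation}
vanishes for every $\mathrm O(L_p)$-invariant Schwartz function $\phi$ on $V_p^n$. Here $\mathrm n(x)$ is half the Gram matrix of $x$. The series has $p$-power level and weight $(k,m+1,\dots,m+1)$. Siegel's operator shows that $\mK_n\subset\mK_{n-1}$, and that \eqref{siegel} is a cusp form when $\varphi\in\mK_{n-1}$.

We have $\mK_1=\ker\Theta$. Indeed the $\mathrm O(L_p)$-orbit of a vector $x$ of non-zero norm is determined by $\mathrm n(x)$ and the largest $j$ with $x\in p^jL_p^\vee$ \cite{Sh}. So it suffices to take for $\phi$ the characteristic function of $L_p^\vee$, and this gives the Fricke transform of $\Theta\varphi$.

Put $\mM^\circ=\mK_{4b}^\perp$ and $\mM'=\mM^\circ\cap\ker\Theta$. Both are stable under the $t_v$, and $\Phi\in\mM^\circ$. Let $\fm$ be the maximal ideal of $\Oo[t_v:v\nmid p\ell]$ given by \eqref{cap}. Let $\T'$ be the quotient of this algebra that acts faithfully on $\mM'_\fm$.

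\begin{thm}\label{cong}
There is a homomorphism $\T'\to\Oo/\Lint$ that sends $t_v$ to the trace of $\Frob_v$ on \eqref{cap}.
\end{thm}

\begin{proof}
We first find $\varphi\in\mM^\circ$ such that $\xi(\Theta\varphi)$ is a unit. Let $L_1\subset\mathcal D^b$ be an orthogonal sum of maximal lattices of $\mathcal D$, and let $P$ be an integral harmonic polynomial of degree $\nu$ on it. Let $L_2\subset\mathcal D^{a-b}$ be a sum of the same kind, or an even lattice containing such a sum with index $p$. Define $\varphi\in\mM$ by
\[
\langle\varphi',\varphi\rangle=\sum_{L_2'}\frac1{\#\Aut L_2'}\sum_{L\supset L_1\oplus L_2'}(\varphi'_L,P),
\]
where $L_2'$ runs over the classes in the genus of $L_2$. The right side is a linear function of the Fourier coefficient of \eqref{siegel} for $\varphi'$ at the Gram matrix of $L_1$, with $n=4b$ and suitable $\phi$. So $\varphi\in\mM^\circ$.

The mass of $L_2$ is a unit times $\zeta(1-w)\prod_{0<j<w}\zeta(1-2j)$, hence a unit. By Lemma \ref{over} and Siegel's theorem, $\Theta\varphi$ is a unit times $\mathbf e(\vartheta_{L_1,P}\,G')$, where $G'$ is the Eisenstein series of the genus of $L_2$. The constant terms of $G'$ at the two cusps are $1$ and $\pm p^{-j}$, with $j=a-b$ or $a-b-1$. So the two series $G'$ span $G_w(z)$ and $G_w(pz)$ over $\Oo$. By Lemma \ref{basis} and Proposition \ref{prim}, $\xi(\Theta\varphi)$ is a unit for some such $\varphi$. In particular $\Phi\notin\lambda\mM$.

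Next we show that $(\mathbf eS)_\fm$ is cyclic, where $t_v$ acts through \eqref{eich}. A residual representation in its support is a quadratic twist of $\bar\rho$. The twisting character is unramified at $p$, because inertia there is unipotent, and at $\ell$, because $\ell>2k$. So it is trivial. Since $a_p^2\not\equiv(p+1)^2p^{k-2}$, no newform of level $p$ occurs, and the degeneracy maps identify $(\mathbf eS)_\fm$ with $S_k(\SL_2(\Z);\Oo)_\fm$. This module is free of rank one over the local Hecke algebra, which is Gorenstein \cite{FJ}.

That algebra is generated by the $T_{v^2}$. Indeed it is generated by the traces of its Galois representation. The subalgebra generated by the $T_{v^2}$ contains their squares, so by Hensel's lemma it contains every trace that is a unit. For any $g$, (H2) gives $g'$ such that $g'$, $gg'$ and $gg'^{-1}$ have unit trace, and $\mathrm{tr}\,g\,\mathrm{tr}\,g'=\mathrm{tr}\,gg'+\det g'\,\mathrm{tr}\,gg'^{-1}$.

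Since $\xi$ is an eigenfunctional, Nakayama's lemma now gives $\Theta\mM^\circ_\fm=(\mathbf eS)_\fm$. By Proposition \ref{rallis}, $\Theta\Phi=\Lint\,\Theta\varphi$ for some $\varphi\in\mM_\fm^\circ$. We may assume that $\Lint$ is not a unit. Then $\Phi-\Lint\varphi$ lies in $\mM'_\fm$, is non-zero mod $\lambda$, and is congruent to $\Phi$ modulo $\Lint$. The theorem follows.
\end{proof}

\section{Galois representations and Selmer groups}\label{s7}

\subsection{Galois representations}
We use two known results.

\begin{thm}[\cite{We}; see {\cite[\S2.7]{BCGP}}]\label{gal2}
A cuspidal eigenform of the weight and level of section \ref{s4} is associated to a semisimple representation $G_\Q\to\GSp_4(\overline\Q_\ell)$. It is unramified outside $2R\ell$, and crystalline at $\ell$ with weights $1-r$, $k-r$, $r+1-k$, $r$. The eigenvalues of $\Frob_v$ have absolute value between $1$ and $v$.
\end{thm}

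The last assertion is the Ramanujan conjecture for non-CAP forms, and is read off from the parameters for CAP forms.

\begin{thm}[\cite{Ar}; see {\cite[\S V.1]{Sc}}, {\cite[\S8.2]{CL}}]\label{galn}
Let $F$ be a cuspidal Siegel eigenform of degree $n$, of $p$-power level and of weight $k_1\ge\dots\ge k_n>n$. There is a semisimple representation of $G_\Q$ of dimension $2n+1$, unramified outside $p\ell$, whose Frobenius eigenvalues are the standard Satake parameters of $F$. It is crystalline at $\ell$ with weights $0$ and $\pm(k_i-i)$. It is a sum of representations $\tau\otimes(1\oplus\epsilon\oplus\dots\oplus\epsilon^{j-1})$, where the eigenvalues of $\tau(\Frob_v)$ have absolute value $v^{(1-j)/2}$.
\end{thm}

We also use Ribet's lattice construction in the form given in \cite[\S\S1.4--1.5]{BC}. Let $\T_0$ be a reduced, finite, flat, local $\Oo$-algebra with residue field $\F$. Suppose that representations of dimension less than $\ell$ are attached to its $\overline\Q_\ell$-points, and that their traces come from a function $G_\Q\to\T_0$. Suppose that modulo a proper ideal $I$ this function is $\sum\mathrm{tr}\,\sigma_i$, where the $\sigma_i$ are residually absolutely irreducible and distinct.

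Then the image $\mA$ of $\T_0[G_\Q]$ in the product of these representations is a generalized matrix algebra. It has idempotents $e_i$, and its $(i,j)$ block has entries in a module $A_{ij}$, with $A_{ii}=\T_0$ and $A_{ij}A_{ji}\subset I$ for $i\ne j$. For $i\neq j$ the $(i,j)$ block defines a class
\[
c_{ij}\in H^1\bigl(\Q,\Hom(\sigma_j,\sigma_i)\otimes B_{ij}\bigr),\qquad B_{ij}=A_{ij}\Big/\Bigl(IA_{ij}+\sum_{n\ne i,j}A_{in}A_{nj}\Bigr).
\]
Its image under any non-zero map $B_{ij}\to\F$ is non-zero. The corresponding extension is a subquotient of the left module $\mA$. So Lemma \ref{FL} applies to it in both of our situations, where the weights lie in an interval of length at most $2k-2$.

\subsection{A Fitting ideal}

\begin{prop}\label{fitt}
We have $\Fitt_\Lambda(X_R)\,\theta'_Q\subset\theta_Q\overline\Lambda$.
\end{prop}

\begin{proof}
If $N$ is odd, the kernel of $X_{2R}\to X_R$ is a quotient of the cokernel of a $3\times3$ matrix with determinant $\mathcal P_2$; this cokernel represents the ramified classes at $2$. So $\mathcal P_2\Fitt X_R\subset\Fitt X_{2R}$ for every $N$. By Proposition \ref{denom} it suffices to prove that $\Fitt X_{2R}\subset J$.

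Assume $J\ne\Lambda$. Let $\T_0$ be the local factor of $\T$ that maps onto $\Lambda/J$. Take $\sigma_1=U\Psi$ and $\sigma_2=(U\Psi)^\vee(1)$. They are residually distinct, as their determinants on inertia at $\ell$ are $\omega^{2-m}$ and $\omega^m$.

The representation at every point of $\T_0$ is irreducible. Otherwise it has a summand reducing to $\overline U$. By Fontaine--Laffaille theory this summand has weights $1-r$ and $k-r$. So its determinant has absolute value $v^{2-m}<1$ at $\Frob_v$, contrary to Theorem \ref{gal2}. It follows that $\Lambda/J$ is finite and that $A_{12}$ is a faithful $\T_0$-module. Hence $\Fitt_{\T_0}A_{12}=0$ and $\Fitt_\Lambda B_{12}\subset J$.

We have $\Hom(\sigma_2,\sigma_1)=(U\otimes U)(-1)\Psi^2$, and we claim that $c_{12}$ takes values in the symmetric tensors. The symplectic adjoint $g^*=\mathrm{sim}(g)g^{-1}$ is an anti-involution of $\mA$. By \cite[\S1.8]{BC} we may assume $e_1^*=e_2$. Write $e_1\mA e_1=\mathrm{End}(Y)$, with $Y$ free of rank two. The anti-involution identifies $e_2\mA e_2$ with $\mathrm{End}(Y^\vee)$, and $e_1\mA e_2$ with $Y\otimes Y\otimes A_{12}$. It acts on the latter by exchanging the two factors $Y$ and applying an involution of $A_{12}$.

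At each point of $\T_0$ the $(-1)$-eigenspace is the Lie algebra of a Siegel unipotent radical, of dimension three. So the involution of $A_{12}$ is $-1$. For $g\in G_\Q$ with blocks $g_{ij}$, the element $g_{12}g_{11}^*$ lies in the $(-1)$-eigenspace, since $gg^*$ is a scalar. Modulo $I$ it is a scalar multiple of the cocycle $g_{12}g_{22}^{-1}$. This proves the claim.

By Lemma \ref{FL}, $c_{12}\in\Sel_{2R}(B_{12})$. The corresponding map $X_{2R}\to B_{12}$ is surjective by Nakayama's lemma. So $\Fitt X_{2R}\subset J$.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
Choose $h$ with $\ord_\lambda\ell^h>\ord_\lambda\theta'_\emptyset$. Call $Q$ \emph{admissible} if, for each $q\in Q$:
\begin{itemize}
\item $q\equiv1\pmod{N\ell^h}$, and $\bar\rho(\Frob_q)$ has eigenvalues $2$ and $1/2$;
\item $\ell$ and all the other primes of $Q$ are $\ell^h$-th powers mod $q$.
\end{itemize}
For such a $q$ we have $T=T^0\oplus T'$ over $\Q_q$. Here $T^0\cong\Oo$, $\Frob_q$ acts trivially on $T^0/\ell^h$, and $\Frob_q-1$ is invertible on $T'$. Fix a generator $\sigma_q$ of tame inertia and a Frobenius lift $\tau_q$ with $\Psi(\tau_q)=1$. Put
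\[
x_q=\Psi^2(\sigma_q)-1,\qquad x_Q=\prod_{q\in Q}x_q,\qquad\mathfrak a=(\ell^h,\ x_q^2:q\in Q).
\]
Then $\Lambda/\mathfrak a=(\Oo/\ell^h)[x_q]/(x_q^2)$.

For a $\Lambda/\mathfrak a$-module $A$ and $c\in\Sel_R(A)$, let $e_q(c)\in A$ be the $T^0$-component of $c(\tau_q)$. It depends only on the class of $c$, and so defines an element $e_q\in X_R/\mathfrak aX_R$. Evaluate $c$ on the relation $\tau_q\sigma_q\tau_q^{-1}=\sigma_q^q$. Since $1+\sigma_q+\dots+\sigma_q^{q-1}$ acts on $A$ as the identity, we get
\begin{equation}\label{rel}
x_qe_q=0 .
\end{equation}

\begin{lemma}\label{core}
There is an admissible $Q$ such that the $e_q$ generate $X_R/\mathfrak aX_R$.
\end{lemma}

\begin{proof}
We follow \cite{MR}. By Nakayama's lemma we must make the group
\[
H_Q=\{c\in\Sel_R(\F):e_q(c)=0\text{ for all }q\in Q\}
\]
vanish. The condition at $q$ is a line in the plane $H^1(\Q_q,\overline T)$, different from the unramified line. In the Greenberg--Wiles formula, $\ell$ contributes $1$, the real place contributes $-1$, and by (H3) all other places contribute $0$. So if $0\ne c\in H_Q$, the dual Selmer group contains some $c^*\ne0$.

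Let $F_0$ be obtained from $\Q$ by adjoining the $R\ell^h$-th roots of unity and the $\ell^h$-th roots of $\ell$ and of the primes in $Q$. Let $F_1=F_0(\bar\rho)$. Since $F_0/\Q$ is solvable, (H2) and Dickson's theorem show that $\mathrm{Gal}(F_1/F_0)$ contains some $\SL_2(\F')$ with index prime to $\ell$. As $\ell\ge7$, this group has no $H^0$ or $H^1$ in the symmetric square. So $c$ and $c^*$ restrict to non-zero homomorphisms on $G_{F_1}$. By irreducibility their images span.

Choose $g_0\in G_{F_0}$ with eigenvalues $2$ and $1/2$. Consider the $g\in G_{F_1}$ such that $c(gg_0)$ lies in the image of $g_0-1$. They form the empty set or a coset of a subgroup of index at least $\ell$, and the same holds for $c^*$. So some $g$ avoids both sets. By the Chebotarev theorem there is a prime $q$ such that $Q\cup\{q\}$ is admissible and both $c$ and $c^*$ are non-zero at $q$.

By global reciprocity, any class in $H_{Q\cup\{q\}}$ is orthogonal to $c^*$ at $q$. It is therefore unramified at $q$, and hence zero at $q$. Thus $H_{Q\cup\{q\}}\subsetneq H_Q$, and the lemma follows by induction.
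\end{proof}

Fix such a $Q$. By \eqref{rel} there is $\delta\in\Fitt X_R$ with $\delta\equiv x_Q\pmod{\mathfrak a}$. By Proposition \ref{fitt},
\begin{equation}\label{main}
\delta\,\theta'_Q=\theta_Q\,y\qquad\text{for some }y\in\overline\Lambda .
\end{equation}

Let $\mathcal P_q=\det(1-q^{-1}\Frob_q\mid T)$, the inverse Euler factor at $q$. It is non-zero and divisible by $\ell^h$. Setting $x_q=0$ sends $\theta_Q$ to $\mathcal P_q\,\theta_{Q\smallsetminus\{q\}}$, because $q$ is trivial in the other groups $\Delta_{q'}$. Hence $\theta_Q\equiv\kappa x_Q\pmod{\mathfrak a}$ with $\kappa\in\overline\Z_\ell$. Comparing the coefficients of $x_Q$ in \eqref{main} gives
\[
\mathbf 1(\theta'_Q)\equiv\kappa\,\mathbf 1(y)\pmod{\ell^h}.
\]
The Euler factors removed from $\theta'_\emptyset$ at the primes of $Q$ are units, since $1\pm2$ and $1\pm\frac12$ are. So the left side has the valuation of $\theta'_\emptyset$. By the choice of $h$ we get $\ord_\lambda\mathbf 1(y)\le\ord_\lambda\mathbf 1(\theta'_Q)$. Applying $\mathbf 1$ to \eqref{main} now yields
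\begin{equation}\label{bound}
\ord_\lambda\mathbf 1(\delta)\le\ord_\lambda\mathbf 1(\theta_Q)=\ord_\lambda\Lint+\sum_{q\in Q}\ord_\lambda\mathcal P_q .
\end{equation}

The module $X_R\otimes_{\Lambda,\mathbf 1}\Oo$ is dual to the Selmer group $\Sel^Q\supset\Sel$ with no conditions at $Q$, and $\mathbf 1(\delta)$ lies in its Fitting ideal. So $\Sel^Q$ is finite, of length at most the right side of \eqref{bound}.

In particular $\Sel$ is finite. By the Euler characteristic formula, $H^1_f(\Q,T^\vee(1))$ has rank zero. It is torsion-free by (H2), so it vanishes. By Poitou--Tate duality, $\Sel^Q/\Sel$ is then the direct sum of the groups $H^1(I_q,T\otimes E/\Oo)^{\Frob_q}$, which have length $\ord_\lambda\mathcal P_q$. Subtracting these lengths proves the theorem.\qed

\subsection{Proof of Theorem \ref{B}}
By Theorem \ref{A} it remains to show that $\length\Sel\ge\ord_\lambda\Lint$. We may assume that $\Lint$ is not a unit. Let $I\subset\T'$ be the kernel of the homomorphism in Theorem \ref{cong}.

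Every point of $\T'$ occurs in $\mK_{n-1}/\mK_n$ for some $n$ with $2\le n\le4b<m$. Then \eqref{siegel} gives a cusp form of degree $n$, to which Theorem \ref{galn} attaches a representation $\sigma$. By Rallis's relation between Satake parameters \cite{Ra}, the eigenvalue of $t_v$ is the trace of $\Frob_v$ on
\begin{equation}\label{big}
\sigma\oplus\bigoplus_{|j|\le m-n}\epsilon^j .
\end{equation}
Its weights lie in $[1-k,k-1]$.

No character in \eqref{big} reduces to $\omega^{m-1}$. Such a character would have weight $m-1$. So it would occur in $\sigma$, and its value on $\Frob_v$ would have absolute value $v^{m-1}$. By Theorem \ref{galn}, $\sigma$ would then have a summand with $j\ge2m-1\ge\dim\sigma$. This makes $\sigma$ a sum of characters, which is impossible because $\ad^0\bar\rho$ is irreducible.

Apply the lattice construction to $\T'$, $I$ and the constituents of \eqref{cap}. Give $\ad^0\rho$ the index $1$ and $\epsilon^{m-1}$ the index $2$, and give the remaining characters indices $i\geq3$. For these, $\Hom(\sigma_2,\sigma_i)=\epsilon^{-j}$ with $1\le j\le2m-2$. We have $H^1_f(\Q_\ell,\Oo(-j))=0$ and $H^1(\Q_p,\omega^{-j})=0$. So the residual classes obtained from $c_{i2}$ are everywhere unramified. They vanish by (H4). Hence $B_{i2}=0$, and
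\[
A_{i2}=\sum_{n\ne i,2}A_{in}A_{n2}\qquad(i\ge3).
\]
Iterate this identity. Each resulting product either reaches the index $1$ or repeats an index, and a repeated index contributes a factor in $I$. By Nakayama's lemma, $A_{i2}=A_{i1}A_{12}$ for $i\ge3$.

It follows first that $B_{12}=A_{12}/IA_{12}$. Secondly, $A_{12}$ is faithful. For if it vanished at a point, all $A_{i2}$ with $i\ne2$ would vanish there, and the image of $e_2$ would be a stable line reducing to $\omega^{m-1}$. Therefore $\Fitt_{\T'}A_{12}=0$, and
\[
\length B_{12}\ge\length\T'/I=\ord_\lambda\Lint .
\]

Finally, $\Hom(\sigma_2,\sigma_1)=\ad^0\rho(1-m)=T$. The eigenvalues of $\Frob_p$ on $\overline T$ are $\pm p^{1-m}$, which differ from $1$ and $p$. So $H^1(\Q_p,\overline T)=0$, and $c_{12}$ is unramified at $p$. By Lemma \ref{FL} it is a Selmer class. As in Proposition \ref{fitt}, it exhibits $B_{12}$ as a quotient of the dual of $\Sel$.\qed

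\end{document}
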